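\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Off-wall separation in the steady Prandtl equation]{Off-wall separation in the steady Prandtl equation and the Moore--Rott--Sears singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the steady Prandtl equation with a smooth adverse pressure gradient, over a wall which moves downstream or is at rest. The inflow need not be monotone, small or well prepared. We describe the solution near every point where it stagnates away from the wall; on a moving wall it cannot break down in any other way. Let $\psi$ be the stream function and $x^*$ the end of the interval of existence. We prove that
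(1) there are finitely many stagnation points $(x^*,\psi^*)$, and each is either inviscid (i.e., $u^2\sim 2p'(x^*)(x^*-x)+a(\psi-\psi^*)^n$ with $a>0$ and $n$ even) or viscous (i.e., the limiting velocity profile is a parabola);
(2) in an ordered family of inflows, viscous points appear only for a null set of parameters, and they do appear at certain thresholds;
(3) when a monotone inflow over a moving wall separates, there is one stagnation point, and $n=2$ unless it is viscous.
The case $n=2$ is the logarithmic singularity of Moore--Rott--Sears separation, which was known from formal asymptotics.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the steady Prandtl system
\begin{equation}\label{p}
\left\{
\begin{array}{ll}
uu_x+vu_y=u_{yy}-p'(x),\quad u_x+v_y=0, & 0<x<X,\ y>0,\\
u(x,0)=b,\quad v(x,0)=0,\quad u(x,\infty)=U(x), & 0<x<X,\\
u(0,y)=u_0(y), & y\geq 0,
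\end{array}
\right.\tag{$P$}
\end{equation}
where $b\geq0$ is a constant, $0<X\leq\infty$, and the outer flow satisfies
\begin{equation}
U\in C^\infty([0,X)),\qquad U>0,\qquad p'=-UU'>0.\tag{$U$}
\end{equation}
The system describes a laminar boundary layer slowed down by a rising pressure. The wall $y=0$ slides downstream with speed $b$. This models a rotating cylinder, and it is the classical steady model for a separation point which travels upstream along a fixed body. The solution exists on a maximal interval $[0,x^*)$, and the layer separates if $x^*<X$. Oleinik and Samokhin \cite[p.~501, Problem 5]{OS} asked for the local structure of the solution near the separation point.

When $b=0$ and $u_0$ is increasing, separation takes place on the wall. Goldstein \cite{G} predicted that $u_y(x,0)$ vanishes like $(x^*-x)^{1/2}$, and Dalibard and Masmoudi \cite{DM} proved this for a class of well prepared data. Shen, Wang and Zhang \cite{SWZ} proved separation for a large class of increasing data, with $u_y(x,0)\leq C(x^*-x)^{1/4}$. Recently Duong, Ghoul, Iyer and Maekawa \cite{DGIM} constructed solutions whose wall shear vanishes like $(x^*-x)^{\ell/2}$, for every integer $\ell\geq1$.

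There is a second mechanism: $u$ may vanish inside the fluid. It is pointed out in \cite[\S1.1]{DM} and excluded there by monotonicity. On a moving wall it is the only mechanism, even for a monotone inflow. Moore \cite{Mo}, Rott \cite{R} and Sears \cite{Se} proposed in the 1950s that separation then means $u=u_y=0$ at an interior point. Sychev \cite{Sy} and Elliott, Smith and Cowley \cite{ESC} found a corresponding singularity by matched asymptotics: the least velocity vanishes like $(x^*-x)^{1/2}$ and the layer thickens logarithmically. Marginal singularities were studied formally by Timoshin \cite{T}. The rigorous works on moving walls that we know, such as \cite{GN}, concern attached flows. We know of no earlier proof of the structure of an off-wall singularity of \eqref{p}, even for special data.

Our aim is to classify these singularities for all inflows and all pressures satisfying $(U)$, and to show that the predicted one is what almost always happens to a monotone inflow over a moving wall. We use the von Mises variables
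\[
\psi=\int_0^y u\,dy,\qquad w(x,\psi)=u^2,\qquad w_\psi=2u_y,\qquad uw_{\psi\psi}=2u_{yy},
\]
in which \eqref{p} becomes
\begin{equation}\label{vm}
w_x=\sqrt w\,w_{\psi\psi}-2p'(x),\qquad w(x,0)=b^2,\qquad w(0,\cdot)=w_0 .
\end{equation}

Two special solutions explain the results. For $p'\equiv1$ they are
\begin{equation}\label{special}
w=2(x^*-x)\qquad\mbox{and}\qquad w=(9/2)^{2/3}|\psi-\psi^*|^{4/3}.
\end{equation}
The first is a uniform stream stopped by the pressure. The second is the parallel flow $u=\frac12(y-y^*)^2$, in which viscosity balances the pressure. Consider a valley of the velocity profile. {\it Case 1.} If the valley is wide, viscosity cannot fill it in time, and its bottom falls like the first solution. {\it Case 2.} If it is narrow, viscosity fills it and the flow goes on. {\it Case 3.} At the transition between the two, the bottom may reach zero with the shape of the second solution. We prove that the solutions \eqref{special} are the only blow-up limits at a stagnation point.

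The method comes from the work of Gu, Lou and Zhou \cite{GLZ} on a Fisher-KPP equation with free boundaries. They identify a transition solution, with no Lyapunov functional, by counting its contacts with a whole family of traveling waves. We apply this idea to the zeros of $w_x+cw_\psi$. For constant $p'$ these are the points where $w$ osculates a traveling wave of speed $c$. In a convex valley there is only one such point when $|c|$ is large, and this forces the limit in Case 3 (Lemma \ref{lem:steep}). A second zero count determines how degenerate Case 1 can be.

We borrow several other ideas. Hermite profiles are familiar from semilinear blow-up and quenching \cite{HV,FG}, and their relation to intersection numbers from \cite{HV,MS}. Our auxiliary functions are in the spirit of Friedman and McLeod \cite{FM}, and \eqref{semi} sharpens a one-sided bound in \cite{SWZ}. The iteration in Lemma \ref{lem:camp} is that of Campanato and Caffarelli \cite{C}. The use of the differentiability of a monotone function goes back to Struwe \cite{St}.

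Section 2 states the theorems. Section 3 contains comparison principles, zero number properties and a priori estimates. In section 4 we classify the stagnation points, and in section 5 we study which type occurs.

\section{Main Results}
We take the inflow from the set $\mathscr X$ of functions $u_0\in C^3_b([0,\infty))$ with
\[
u_0>0\mbox{ in }(0,\infty),\quad u_0(0)=b,\quad u_0(\infty)=U(0),\quad u_0''(0)=p'(0).
\]
If $b=0$ we add Oleinik's conditions $u_0'(0)>0$ and $u_0''(y)-p'(0)=O(y^2)$. When $x^*<X$, we will see that $w$ extends continuously to $x=x^*$, $\psi>0$. The {\it stagnation points} are the elements of
\[
\cS:=\{\psi>0\mid w(x^*,\psi)=0\}.
\]
We name two possible behaviors as $(x,\psi)\to(x^*,\psi^*)$, where $\psi^*\in\cS$.
\begin{itemize}
\item {\it inviscid of order $n$}: $n\geq2$ is even and, for some $a,\gamma>0$,
\begin{equation}\label{inv}
w=2p'(x^*)(x^*-x)+a(\psi-\psi^*)^n+O\big((x^*-x)^{3/2}+|\psi-\psi^*|^{n+\gamma}\big);
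\end{equation}
\item {\it viscous}: $u_{yy}$ stays between two positive constants and
\begin{equation}\label{vis}
w=\big(\tfrac92p'(x^*)\big)^{2/3}|\psi-\psi^*|^{4/3}+o\big(x^*-x+|\psi-\psi^*|^{4/3}\big).
\end{equation}
\end{itemize}

\begin{thm}[classification]\label{thm:class}
Assume $u_0\in\mathscr X$ and $x^*<X$. Then $\cS$ is finite, and it is not empty if $b>0$. At each stagnation point both $u$ and $u_y$ tend to $0$, and the point is either inviscid or viscous.
\end{thm}

\noindent
The two types look quite different in the physical plane. By \eqref{inv}, the thickness $\int d\psi/u$ of a stream tube around an inviscid point blows up like $|\ln(x^*-x)|$ if $n=2$, and like $(x^*-x)^{1/n-1/2}$ if $n\geq4$. Around a viscous point it stays bounded, because $1/u\leq Cw_{\psi\psi}$ there.

Next we show that viscous points are exceptional. Call a family $\{u_0^\sigma\}\subset\mathscr X$, with $\sigma$ in an interval, {\it ordered} if
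\[
w_0^{\sigma'}-w_0^\sigma\geq(\sigma'-\sigma)\phi\quad\mbox{for }\sigma<\sigma',
\]
where $\phi\geq0$ is continuous and $\phi\not\equiv0$. An example is $w_0+\sigma\phi$ with $\phi\in C_c^\infty((0,\infty))$.

\begin{thm}[the generic case]\label{thm:generic}
{\rm (i)} In any ordered family, the set of $\sigma$ for which the solution has a viscous point has Lebesgue measure zero.

{\rm (ii)} If $p''\geq0$ and $u_0''\leq p'(0)$, there is no viscous point.
\end{thm}

The orders are controlled by the number of valleys of the inflow. Let $N$ be the supremum over $c$ of the number of components of $\{y\geq0\mid u_0(y)<c\}$. Thus $N=1$ if $u_0$ is monotone, or first decreasing and then increasing.

\begin{thm}[the Moore--Rott--Sears singularity]\label{thm:MRS}
Assume $u_0\in\mathscr X$ and $x^*<X$, and assign the order $2$ to viscous points.

{\rm (i)} The sum of the orders of all stagnation points is at most $2N$ if $b>0$, and at most $2N-2$ if $b=0$.

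{\rm (ii)} Let $b>0$ and $N=1$. Then $\cS=\{\psi^*\}$. Unless $\psi^*$ is viscous, \eqref{inv} holds with $n=2$, and the height $y(x,\psi)$ of the streamlines satisfies, as $x\to x^*$,
\[
y(x,\psi^*)\sim\frac{|\ln(x^*-x)|}{2\sqrt a},\qquad y(x,\psi)\sim\frac{|\ln(x^*-x)|}{\sqrt a}\quad(\psi>\psi^*),
\]
\[
\frac{u(x,y(x,\psi^*)+z)}{\sqrt{2p'(x^*)(x^*-x)}}\to\cosh(\sqrt a\,z)\quad\mbox{locally uniformly in }z\in\R.
\]
\end{thm}

\noindent
Theorems \ref{thm:generic} and \ref{thm:MRS} together justify the formal picture. Remark \ref{rem:sep} gives monotone inflows with $x^*<X$. The last theorem shows that the viscous alternative cannot be removed from Theorem \ref{thm:class}.

\begin{thm}[the transition case]\label{thm:trans}
Assume $b>0$. There exist an ordered family $w_0+\sigma\phi$ $(\sigma\geq0)$ and numbers $\sigma^*\geq0$, $x_1\in(0,X)$ such that $x^*\leq x_1/2$ for $\sigma\leq\sigma^*$ and $x^*>x_1$ for $\sigma>\sigma^*$. For $\sigma=\sigma^*$ all stagnation points are viscous.
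\end{thm}

\noindent
We do not determine the exact rate of $\min u=o(\sqrt{x^*-x})$ at a viscous point, and we do not construct points of order $n\geq4$. Separation on a fixed wall itself is not studied here.

\section{Preliminaries}
From now on $u=\sqrt w$ and $s:=u_{yy}=\frac12uw_{\psi\psi}=\frac12w_x+p'$ are regarded as functions of $(x,\psi)$. For the standard parabolic estimates we refer to \cite{L}.

\subsection{Solutions and the comparison principle}
If $b>0$, then \eqref{vm} is uniformly parabolic. It has a classical solution which depends continuously on the data and continues, within $[0,X)$, as long as $\inf w$ stays away from $0$. If $b=0$ we use Oleinik's solution \cite[Theorem 2.1.1]{OS} (see also \cite[Proposition 1.1]{DM}).

In both cases the following holds on each interval $[0,x_1]\subset[0,x^*)$. The functions $w,w_\psi,w_x$ are bounded and continuous, $w_x=0$ on the wall, and $w$ has a positive lower bound outside any neighborhood of the wall. If $b=0$, then $w_\psi\geq c>0$ and $w_x=O(\psi^{1/2})$ near the wall.

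The solution is smooth for $x,\psi>0$, and \eqref{vm} gives
\begin{equation}\label{id}
\begin{gathered}
(\partial_x-u\partial_\psi^2)F(w)=-2p'F'(w)-uF''(w)w_\psi^2,\\
(\partial_x-u\partial_\psi^2)w_\psi=\frac{w_\psi w_{\psi\psi}}{2u},\qquad
(\partial_x-u\partial_\psi^2)s=\frac{s(s-p')}{w}.
\end{gathered}
\end{equation}
For a second solution $\tilde w=\tilde u^2$ put
\[
\tilde\cL:=\partial_x-\tilde u\,\partial_\psi^2-\frac{w_{\psi\psi}}{u+\tilde u},\qquad
\cL:=\partial_x-u\,\partial_\psi^2-\frac sw .
\]
Thus $\cL$ is the case $\tilde w=w$, and
\[
\tilde\cL(w-\tilde w)=0,\qquad \cL w_\psi=0,\qquad \cL w_x=-2p''.
\]

\begin{lem}\label{lem:comp}
{\rm (i)} If $\tilde w_0\leq w_0$, then $\tilde w\leq w$ while both exist. If $p''\geq0$ and $u_0''\leq p'(0)$, then $w_x\leq0$.

{\rm (ii)} Let $\alpha>0$. Wherever $\tilde u\leq u$ and $s\geq2\alpha p'$, we have $\tilde\cL(w^{-\alpha})\leq0$.
\end{lem}
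\begin{proof}
(i) For $b>0$ this is the usual maximum principle. For $b=0$, near the wall $\tilde u\geq c\psi^{1/2}$ and the zero order coefficient is $O(1/\psi)$. So $e^{Kx}\psi^{1/4}$ is a strict upper solution for large $K$. Any positive multiple of it dominates $|w-\tilde w|$ and $|w_x|$ near $\psi=0$ and $\psi=\infty$, and the maximum principle applies again.

(ii) Dropping a negative multiple of $w_\psi^2$ and using $w_{\psi\psi}\geq0$, we get
\[
\tilde\cL(w^{-\alpha})\leq\alpha w^{-\alpha-1}\big(2p'-(u-\tilde u)w_{\psi\psi}\big)-\frac{w_{\psi\psi}}{2u}w^{-\alpha}\leq(2\alpha p'-s)w^{-\alpha-1}.\qedhere
\]
\end{proof}

\subsection{Zero number arguments}
\begin{lem}\label{lem:zero}
Let $V$ be continuous on $[x_1,x_2]\times[\psi',\psi'']$, where $x_2<x^*$, and solve $V_x=uV_{\psi\psi}$ off the parabolic boundary.

{\rm (i)} Assume $x_1,\psi'>0$ and $V\neq0$ on the lateral sides. Then for $x>x_1$ the number of zeros of $V(x,\cdot)$ is finite and nonincreasing, and it drops whenever a zero is multiple.

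{\rm (ii)} If $V(x_2,\cdot)$ has alternating signs at $k$ points, then $V$ has the same signs, in the same order, at $k$ points of the parabolic boundary.
\end{lem}

Part (i) is Angenent's theorem \cite{A} (see also \cite[\S3.4]{GLZ}). Part (ii) is the argument of \cite{Ma}: each component of $\{V\neq0\}$ reaches the parabolic boundary by the maximum principle, and paths on which $V$ has opposite signs cannot cross.

\subsection{A priori estimates}
Fix $\bar x<X$, and put $\kappa:=\min_{[0,\bar x]}p'$ and $M:=\sup u_0$. In this subsection $0\leq x<\min\{x^*,\bar x\}$, and the constants do not depend on $x$. The maximum principle gives $u\leq M$.

\begin{lem}\label{lem:apriori}
There exist $K_0,c,\psi_0>0$ such that
\begin{equation}\label{semi}
w_{\psi\psi}\geq-K_0,\qquad\mbox{hence}\qquad w_x\geq-2p'-K_0u,
\end{equation}
and $w\geq c(b^2+\psi^{4/3})$ for $\psi\leq2\psi_0$. Moreover $w-U^2\to0$ as $\psi\to\infty$, uniformly in $x$.
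\end{lem}
\begin{proof}
By \eqref{id}, $\zeta:=s+Ku$ satisfies
\[
\zeta_x-u\zeta_{\psi\psi}+\frac{p'}w\zeta=\frac{s^2}w+Ku_\psi^2\geq0 .
\]
It is positive on the wall, where $s=p'$. It is nonnegative at $x=0$ if $K$ is large. So $\zeta+\ep\psi$ has no negative minimum for any $\ep>0$, which gives \eqref{semi}.

The function $w-U^2$ solves $V_x=uV_{\psi\psi}$. Hence $|w-U^2|\leq\ep+C_\ep e^{Mx-\psi}$ for every $\ep>0$, which proves the last statement.

If $b>0$, we compare $w$ with $k(3\psi_0-\psi)^{4/3}$ on $[0,3\psi_0]$. This is a strict lower solution if $\frac49k^{3/2}>2\max p'$, and it lies below $w_0$ and $b^2$ if $\psi_0$ is small.

Let $b=0$. By \eqref{semi} and $0\leq w\leq M^2$ we have $w_\psi\leq C$, so $w\leq C\psi$. Set
\[
J:=w_\psi-\ep w^{1/4}+(K_0+1)\psi\ \geq\ w_\psi(x,0)+\psi-\ep w^{1/4}.
\]
For small $\ep$, $J$ is positive at $x=0$, near the wall, and for $\psi\geq\ep M^{1/2}$. Suppose that $J$ has a first zero. There $w\leq C\ep$ and $J_x-uJ_{\psi\psi}\leq0$. From $J_\psi=0$ and \eqref{semi} we get $w_\psi>0$, and from $J=0$ we get $w_\psi\leq\ep w^{1/4}$. Then \eqref{id} gives
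\[
J_x-uJ_{\psi\psi}\geq\ep w^{-3/4}\Big(\frac{p'}2-\frac{K_0u}2-\frac{3\ep^2}{16}\Big)>0
\]
for small $\ep$, a contradiction. So $J>0$.

Now $w>c\psi^{4/3}$ for $\psi$ close to $0$. At a first point of equality we would have
\[
\tfrac43c\psi^{1/3}\geq w_\psi>\ep c^{1/4}\psi^{1/3}-(K_0+1)\psi.
\]
This is impossible for $\psi\leq2\psi_0$ if $c$, and then $\psi_0$, are small.
\end{proof}

By this lemma we can fix an interval $I=[\psi_0,\psi_1]$, as large as we wish, such that $w\geq c>0$ near its endpoints and on $[\psi_1,\infty)$. All stagnation takes place inside $I$. Near $\partial I$ the equation is uniformly parabolic, so $w_\psi$ and $w_x$ are bounded there.

\begin{lem}\label{lem:grad}
For $\psi\in I$ we have $|w_\psi|\leq Kw^{1/4}$ and $|w_x|\leq C$.
\end{lem}
\begin{proof}
Take $K^2>8\max p'$ so large that $J:=\pm w_\psi-Kw^{1/4}$ is negative on the parabolic boundary. At a first zero of $J$ we have $w_{\psi\psi}=K^2/(4u)$, and \eqref{id} gives
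\[
0\leq J_x-uJ_{\psi\psi}=\tfrac K{16}(8p'-K^2)w^{-3/4}<0 .
\]
Hence $J<0$.

It remains to bound $w_x$ at a point $(x',\psi')$ away from the parabolic boundary. With $\delta=w(x',\psi')$, put
\begin{equation}\label{scale}
W(t,\psi):=\delta^{-1}w(x'+\delta t,\psi'+\delta^{3/4}\psi).
\end{equation}
This scaling preserves the form of the equation and the bound just proved. By that bound and \eqref{semi}, $W$ and $W_\psi$ are bounded on a cylinder $[-\rho,0]\times[-\rho,\rho]$ of fixed size. If $W(t_1,0)\leq\frac14$, comparison with $\frac12+C_1\psi^2+C_2(t-t_1)$ gives $1\leq\frac12+C_2|t_1|$. So $W\geq\frac18$ on a smaller cylinder of fixed size. Interior estimates now bound $W_t(0,0)=w_x(x',\psi')$.
\end{proof}

In particular, if $x^*<X$ then $w$ extends continuously to $x=x^*$, and smoothly where it stays positive. The next lemma says that a wide valley stagnates quickly.

\begin{lem}\label{lem:wide}
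There is $L>0$ with the following property. If $w(x',\cdot)\leq\delta$ on an interval $\{|\psi-\psi'|\leq L\delta^{3/4}\}\subset I$, then $\min\{x^*,\bar x\}\leq x'+\delta/\kappa$.
\end{lem}
\begin{proof}
Otherwise, by Lemma \ref{lem:grad}, $w\leq C_1\delta$ on this interval for $x'\leq x\leq x'+\delta/\kappa$. The function
\[
\bar w:=\delta-\tfrac32\kappa(x-x')+(C_1+1)L^{-2}\delta^{-1/2}(\psi-\psi')^2
\]
dominates $w$ on the parabolic boundary, and $\bar w_x-u\bar w_{\psi\psi}\geq-2\kappa$ if $L$ is large. So $w(x'+\delta/\kappa,\psi')\leq-\delta/2$, which is absurd.
\end{proof}

If $b>0$, the constants in this subsection are locally uniform in $\sigma$ for data $w_0+\sigma\phi$ with $\phi\in C_c^\infty((0,\infty))$.

\subsection{Approximation by heat polynomials}
Let $Q_r:=\{-r^2<\theta<0,\ |\psi|<r\}$, and let $\|\cdot\|_r$ be the supremum norm on $Q_r$. We call $h$ {\it caloric} if $h_\theta=h_{\psi\psi}$. Let $H_n$ be the caloric polynomial with $H_n(0,\psi)=\psi^n$. It is parabolically homogeneous of degree $n$. For $\theta<0$ it is a rescaled Hermite polynomial, with $n$ simple real zeros.

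\begin{lem}\label{lem:camp}
Let $d>0$ be a noninteger. Assume that for each $r\leq r_0$ there is a caloric function $h_r$ with $\|V-h_r\|_{r/2}\leq Ar^d$. Then some linear combination $\Pi$ of the $H_i$, $i<d$, satisfies
\[
\|V-\Pi\|_r\leq C_d\,(A+r_0^{-d}\|V\|_{r_0})\,r^d\quad\mbox{for }r\leq r_0 .
\]
\end{lem}
\begin{proof}
For $\lambda\leq\frac14$, a caloric function $h$ differs on $Q_{\lambda r}$ from its Taylor polynomial of parabolic degree less than $d$ by at most $C_0\lambda^{\lceil d\rceil}\|h\|_{r/2}$. Fix $\lambda$ with $C_0\lambda^{\lceil d\rceil}\leq\lambda^d/4$. Put $r_j=\lambda^jr_0$, $\Pi_0=0$ and $B=2\lambda^{-d}A+r_0^{-d}\|V\|_{r_0}$.

If $\|V-\Pi_j\|_{r_j}\leq Br_j^d$, define $\Pi_{j+1}$ by adding to $\Pi_j$ the Taylor polynomial of $h_{r_j}-\Pi_j$. Then
\[
\|V-\Pi_{j+1}\|_{r_{j+1}}\leq Ar_j^d+\tfrac14\lambda^d(A+B)r_j^d\leq Br_{j+1}^d .
\]
The coefficient of $H_i$ changes by $O(Br_j^{d-i})$ at this step. So $\Pi_j$ converges to the required $\Pi$.
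\end{proof}

\section{Classification of the stagnation points}
In this section $x^*<X$, $\bar x=x^*$ and $\psi^*\in\cS$. Multiplying $x$ and $\psi$ by constants, we may assume $p'(x^*)=1$. We write $t=x-x^*$ and translate $\psi^*$ to $0$. By \eqref{semi},
\[
s_*:=\liminf_{(t,\psi)\to(0,0),\ t<0}s(t,\psi)\geq0 .
\]
We show that the point is inviscid if $s_*=0$ and viscous if $s_*>0$.

\subsection{Blow-up limits}
Rescale as in \eqref{scale} around points $P_j\to(0,0)$, with $\delta_j\to0$ and $\delta_j\geq w(P_j)$. By Lemmas \ref{lem:apriori} and \ref{lem:grad}, a subsequence converges locally uniformly in $(-\infty,0]\times\R$ to a function $W\geq0$. It is convex in $\psi$ and satisfies
\begin{equation}\label{limit}
|W_\psi|\leq KW^{1/4},\qquad -2\leq W_t\leq C .
\end{equation}
Where $W>0$ the convergence is smooth and $W_t=\sqrt W\,W_{\psi\psi}-2$. Let $\Omega$ be the set of limits obtained with $P_j=(0,0)$.

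\begin{lem}\label{lem:rigid}
If $W>0$ and $W_{\psi\psi}=0$ at $(t_1,\psi')$, then $W\equiv W(t_1,\psi')+2(t_1-t)$ for $t\leq t_1$.
\end{lem}
\begin{proof}
Apply the strong maximum principle to $\frac12\sqrt W\,W_{\psi\psi}\geq0$, using \eqref{id}. It shows that $W(t_1,\cdot)$ is affine on the interval of positivity containing $\psi'$. By the first bound in \eqref{limit} it is constant, and the interval is $\R$. The same principle gives $W_{\psi\psi}=0$, so $W_t=-2$, at all earlier times.
\end{proof}

\begin{lem}\label{lem:flat}
If $s_*=0$, then the function $-2t$ belongs to $\Omega$.
\end{lem}
\begin{proof}
{\it Step 1.} Take $P_j=(t_j,\psi_j)\to(0,0)$ with $s(P_j)\to0$, and $\delta_j=w(P_j)$. By Lemma \ref{lem:rigid} the limit is $1-2t$. So for any fixed large $R$ and all large $j$,
\[
w(t_j,\psi)\leq2\delta_j\quad\mbox{for }|\psi-\psi_j|\leq R\delta_j^{3/4}.
\]
Lemma \ref{lem:wide} gives $|t_j|\leq2\delta_j/\kappa$. Hence $w(0,\cdot)\leq C\delta_j$ on this interval, with $C$ independent of $R$. One of its endpoints has modulus at least $R\delta_j^{3/4}$. Therefore
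\[
\liminf_{\psi\to0}|\psi|^{-4/3}w(0,\psi)=0.
\]
By convexity, some $W\in\Omega$ has $W(0,\cdot)=0$ on $[0,1]$ or on $[-1,0]$. We treat the first case; the other is symmetric.

{\it Step 2.} By \eqref{limit}, $W\leq2|t|$ on $[0,1]$. By convexity, $|W_\psi|\leq16|t|$ on $[\frac18,\frac78]$. We claim that $W\geq\kappa|t|/4$ on $[\frac14,\frac34]$ for small $|t|$. If not, $W(t,\cdot)<\kappa|t|/2$ on an interval of length $\kappa/32$. This contradicts Lemma \ref{lem:wide}, applied before passing to the limit with $\delta=\kappa|t|\delta_j/2$.

So $Z:=2|t|-W\geq0$ solves $Z_t=\sqrt W Z_{\psi\psi}$ there. This equation is uniformly parabolic in the time variable $-|t|^{3/2}$. Since $Z\to0$ as $t\to0$, the Krylov--Safonov Harnack inequality gives $Z=0$ near $\psi=\frac12$ for small $|t|$. Lemma \ref{lem:rigid} yields $W\equiv-2t$.
\end{proof}

\subsection{Inviscid points}
Put
\begin{equation}\label{head}
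\varpi(t):=2\big(p(x^*)-p(x)\big),\qquad Y:=w-\varpi,\qquad\theta(t):=-\int_t^0\sqrt\varpi .
\end{equation}
Up to normalization, $Y$ is the total head. It satisfies
\[
Y_t=uY_{\psi\psi},\qquad Y(0,0)=0,\qquad Y(0,\cdot)\geq0 .
\]
We have $\varpi\sim2|t|$, and $|\theta|$ is comparable to $|t|^{3/2}$. The cylinders $Q_r$, with $r$ small, refer to the variables $(\theta,\psi)$.

\begin{lem}\label{lem:approx}
Assume $\|Y\|_r\leq\ep r^{4/3}$ with $0<\ep\leq1$. Let $V$ and $F$ be smooth and bounded in $Q_r$, with $V_t-uV_{\psi\psi}=F$. Then there is a caloric function $h$ with
\[
\|V-h\|_{r/2}\leq C\big(\ep^{1/4}\|V\|_r+r^{4/3}\|F\|_r\big).
\]
\end{lem}
\begin{proof}
The solution with source $F$ and zero parabolic boundary values is bounded by $Cr^{4/3}\|F\|_r$, so we may assume $F=0$. After scaling we may assume $r=1$ and $\|V\|_1=1$. We may also assume that $\ep$ is small. Put $t_1=-\ep^{1/2}$.

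For $t\leq t_1$ the equation reads $V_\theta=AV_{\psi\psi}$, with $A=\sqrt{1+Y/\varpi}=1+O(\ep^{1/2})$. On $Q':=Q_{7/8}\cap\{t\leq t_1\}$, the interior $L^4$ estimate bounds $V_{\psi\psi}$ in $L^4$ and $V_\psi$ in $L^\infty$. Let $h_0$ be the caloric function in $Q'$ with the parabolic boundary values of $V$. Then
\[
|V-h_0|\leq C\|(A-1)V_{\psi\psi}\|_{L^4}\leq C\ep^{1/2}\quad\mbox{in }Q'.
\]

For $t\geq t_1$ we have $u\leq1$. Given $|\psi'|\leq\frac12$, compare $V$ on $|\psi-\psi'|\leq\frac14$ with
\[
V(t_1,\psi')\pm C\Big(\ep^{1/4}+\ep^{-1/4}\big[(\psi-\psi')^2+2(t-t_1)\big]\Big).
\]
This gives $|V(t,\psi')-V(t_1,\psi')|\leq C\ep^{1/4}$ for $t_1\leq t<0$. Finally, $|\theta(t_1)|\leq C\ep^{3/4}$ and $\partial_\theta h_0$ is bounded in the interior. So $h(\theta,\psi):=h_0(\theta+\theta(t_1),\psi)$ has the required property.
\end{proof}

\begin{prop}\label{prop:inv}
If $s_*=0$, the stagnation point is inviscid.
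\end{prop}
\begin{proof}
{\it Step 1. Power decay.} Put $\ep(r):=r^{-4/3}\|Y\|_r$. By Lemma \ref{lem:flat}, $\liminf_{r\to0}\ep(r)=0$. Let $\ep(r)\leq1$ and $\lambda\leq\frac14$. Lemma \ref{lem:approx} and Taylor's formula give constants $\alpha_0,\alpha_1$ with
\[
\|Y-\alpha_0-\alpha_1\psi\|_{\lambda r}\leq\eta:=C\big(\lambda^2+\ep(r)^{1/4}\big)\|Y\|_r .
\]
Since $Y(0,0)=0$ and $Y(0,\pm\lambda r)\geq0$, we get $|\alpha_0|\leq\eta$ and $|\alpha_1|\lambda r\leq2\eta$. Thus $\|Y\|_{\lambda r}\leq4\eta$.

Fix $\lambda$, and then $\ep_0$, so that $4\eta\leq\lambda^{5/3}\|Y\|_r$ whenever $\ep(r)\leq\ep_0$. Then also $\ep(\lambda r)\leq\ep_0$, so the step can be repeated. We obtain $\|Y\|_r=O(r^{5/3})$ and $\ep(r)^{1/4}=O(r^{1/12})$.

{\it Step 2. The leading term.} Suppose $\|Y\|_r=O(r^e)$ with $e\geq\frac53$. Choose a noninteger $d\in[e+\frac1{24},e+\frac1{12}]$. By Lemmas \ref{lem:approx} and \ref{lem:camp}, $\|Y-\Pi\|_r=O(r^d)$, and $\Pi$ can only contain degrees in $[e,d)$. If $\Pi=0$, we repeat with $d$ in place of $e$.

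If this process stops, then $\|Y-aH_n\|_r=O(r^{n+\gamma})$ with $a\neq0$, $n\geq2$ and $\gamma>0$. Since $Y(0,\cdot)\geq0$, $n$ is even and $a>0$. As $H_n=\psi^n+O(|\theta|)$ and $\varpi=2|t|+O(t^2)$, this is \eqref{inv}.

{\it Step 3. The process stops.} Otherwise $\|Y\|_r=O(r^k)$ for every $k$. For small $|t|$ we have $Y\geq c>0$ on $\partial I$. By Lemma \ref{lem:zero} (i), for $t$ close to $0$ the function $Y(t,\cdot)$ has a fixed number $Z$ of zeros in $I$, all simple. Fix an integer $J>Z$. We construct a solution of the same linear equation which behaves like $H_J$.

For $0\leq j\leq J$ put
\[
F_j:=(\partial_t-u\partial_\psi^2)H_j=(\sqrt\varpi-u)\,\partial_\psi^2H_j.
\]
Since $|\sqrt\varpi-u|\leq|Y|^{1/2}$, we have $\|F_j\|_r=O(r^k)$ for every $k$. Let $\chi$ be a smooth cutoff equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,0]$. For small $\eta>0$, let $V_j$ solve
\[
(\partial_t-u\partial_\psi^2)V_j=\chi(\theta/\eta)F_j\ \mbox{ in }I,\qquad V_j=0\ \mbox{ on }\partial I\mbox{ and for }\theta\leq-2\eta .
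\]
These functions are bounded uniformly in $\eta$. Lemmas \ref{lem:approx} and \ref{lem:camp} give caloric polynomials $\Pi_j$ of degree at most $J$ such that
\[
\|V_j-\Pi_j\|_r\leq Cr^{J+1/2},
\]
with $C$ independent of $\eta$. Take $r=2\sqrt\eta$ and use $V_j=0$ for $\theta\leq-2\eta$. This shows that all coefficients of $\Pi_j$ are $O(\eta^{1/4})$.

So for a small fixed $\eta$, the $H_j-\Pi_j$ form a basis of the caloric polynomials of degree at most $J$. Hence some linear combination $V$ of the $H_j-V_j$ satisfies
\[
V_t=uV_{\psi\psi}\ \mbox{ for }\theta>-\eta,\qquad\|V-H_J\|_r=O(r^{J+1/2}).
\]
Fix $t_1$ close to $0$. For small $\mu>0$, the function $Y+\mu V$ has $Z$ zeros at time $t_1$, and it is positive on $\partial I$ for $t_1\leq t<0$. But $\|Y+\mu V-\mu H_J\|_r=o(r^J)$. So it has at least $J>Z$ sign changes when $t$ is close to $0$. This contradicts Lemma \ref{lem:zero}.
\end{proof}

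\subsection{Viscous points}\label{sub:vis}
Now assume $s_*>0$. Then $w$ is uniformly convex in $\psi$ near $(0,0)$, so $0$ is an isolated zero of $w(0,\cdot)$. We can choose a box
\[
B=[t_0,0)\times[-\ell,\ell]
\]
in which $0<c_0\leq s\leq C$, and such that $w>0$ and $\pm w_\psi>0$ on the sides $\psi=\pm\ell$, up to $t=0$.

The function $w(t,\cdot)$ has a unique minimum point $\xi(t)$ in $(-\ell,\ell)$, which is smooth in $t$. Put $m(t):=w(t,\xi(t))$. Since $m>0$ and $m\to0$, we may choose $t_0$ with $m'(t_0)<0$. The next lemma is the key step.

\begin{lem}\label{lem:steep}
There is $C$ such that $w_t\leq C|w_\psi|$ on $[-\ell,\ell]$ at every time $t\in[t_0,0)$ with $m'(t)<0$.
\end{lem}
\begin{proof}
{\it Step 1. Preparation.} Put $g:=1/p'$ and $q:=gw_t+\frac12g'\psi w_\psi$. We have $\cL(gw_t)=2g's$ and $\cL(\psi w_\psi)=-4s$. Hence $\cL q=\frac12g''\psi w_\psi$, and so, for some $K_1>0$,
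\begin{equation}\label{Lq}
|\cL q|\leq K_1|w_\psi|,\qquad\cL w_\psi=0\qquad\mbox{in }B .
\end{equation}
Since $q(t,\xi(t))=gm'(t)$, it suffices to prove $q\leq C|w_\psi|$ at the times when $q(t,\xi(t))<0$.

Let $D>0$ solve $\cL D=0$ in $B$ with $D=1$ on the parabolic boundary. By Sard's theorem, $(q+\ep D)(t,\xi(t))$ has only simple zeros in $t$ for almost every $\ep$. The argument below applies to $q+\ep D$ with constants independent of small $\ep$, and one can then let $\ep\to0$. So we may assume that $q(t,\xi(t))$ has only isolated zeros $t_1<t_2<\cdots$ in $(t_0,0)$.

We say that a time $t$ has {\it property $(A)$} if, for every $c>A$, each of the sets
\[
\{\psi\mid q>c|w_\psi|\},\qquad\{\psi\mid q<-c|w_\psi|\}
\]
is either empty or an interval containing $\xi(t)$. At a time $t_i$ with $i\geq1$ this simply means $|q|\leq A|w_\psi|$.

The time $t_0$ has property $(A_0)$ for some $A_0$. Indeed, near $\xi(t_0)$ we have $q<0$ and $(q/w_\psi)_\psi>0$ on both sides, and elsewhere $q/w_\psi$ is bounded. We enlarge $A_0$ so that $|q|\leq A_0|w_\psi|$ on the sides of $B$.

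{\it Step 2. Between two zeros.} Let $t_i$ have property $(A)$ with $A\geq A_0$. Assume $q(t,\xi(t))<0$ from $t_i$ until the next zero; in the opposite case replace $q$ by $-q$. Then $q\leq A|w_\psi|$ at $t_i$. By \eqref{Lq} and the maximum principle on each side of the curve $\xi$,
\begin{equation}\label{oneside}
q\leq\big(A+K_1(t-t_i)\big)|w_\psi|
\end{equation}
up to $t_{i+1}$, or up to $0$ if there is no further zero.

{\it Step 3. At the next zero.} Put $\delta:=K_1(t_{i+1}-t_i)$. We claim that $t_{i+1}$ has property $(A+3\delta)$. At that time $q/w_\psi$ is continuous across $\xi$. Using \eqref{oneside} on both sides, we see that its value at $\xi$ lies in $[-A-\delta,A+\delta]$.

If the claim fails, there are $c>A+2\delta$ and a point $P$ at time $t_{i+1}$ where $q<-(c+\delta)|w_\psi|$. Suppose that $P$ is on the right of $\xi$; the other side is symmetric. In the region $\{t_i\leq t\leq t_{i+1},\ \xi(t)\leq\psi\leq\ell\}$ set
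\[
G_\pm:=q+\big(c\pm K_1(t-t_i)\big)w_\psi .
\]
Then $G_-\leq G_+$ and $\cL G_-\leq0\leq\cL G_+$. Also $G_+(P)<0$, and $G_+>0$ on $\psi=\ell$.

By the maximum principle, the component of $\{G_+<0\}$ containing $P$ meets the curve $\xi$ or the line $t=t_i$. In the latter case it meets $\xi$ as well, by property $(A)$. So a path along which $G_-<0$ joins $P$ to the curve $\xi$.

On the other hand, $c-\delta>A+\delta$. Hence at time $t_{i+1}$ we have $G_->0$ immediately to the right of $\xi$. The component of $\{G_->0\}$ containing these points does not meet $\xi$, where $G_-=q\leq0$. The path separates it from $t=t_i$ and from $\psi=\ell$. This contradicts the maximum principle and proves the claim.

By induction every $t_i$ has property $(A_0+3K_1(t_i-t_0))$. The lemma now follows from \eqref{oneside}.
\end{proof}

\begin{prop}\label{prop:vis}
If $s_*>0$, the stagnation point is viscous.
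\end{prop}
\begin{proof}
By compactness, \eqref{vis} follows if every $W\in\Omega$ equals $(9/2)^{2/3}|\psi|^{4/3}$. The inequality $w_{\psi\psi}\geq2c_0w^{-1/2}$ is invariant under the scaling. So $W(t,\cdot)$ is strictly convex and tends to infinity on both sides. Its minimum $\bar m(t)$ is continuous, and $\bar m(0)=0$.

{\it Step 1. $\bar m\equiv0$.} Otherwise there are $t'<t''\leq0$ such that $\bar m>0$ on $[t',t'')$, $\bar m(t'')=0$ and $\bar m'(t')<0$. Then $m'(\delta_jt')<0$ for large $j$. The scaling multiplies the constant in Lemma \ref{lem:steep} by $\delta_j^{1/4}$. Therefore $W_t(t',\cdot)\leq0$ on $\R$.

The bounded function $-W_t$ solves the linearized equation of $W$. On compact subintervals of $[t',t'')$, its zero order coefficient is bounded and its diffusion coefficient is $O(1+|\psi|^{2/3})$. By the weak and strong maximum principles, $-W_t>0$ wherever $W>0$ and $t'<t\leq t''$.

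Take a box ending at time $t''$ around the zero of $W(t'',\cdot)$. On its parabolic boundary, $W$ and $-W_t$ have positive lower bounds. Lemma \ref{lem:comp} (ii), applied to $W$ with $\alpha=c_0/2$, gives $-W_t\geq\ep W^{-\alpha}$ in the box for some $\ep>0$. This contradicts \eqref{limit}.

{\it Step 2. The profile.} On either side of the zero of $W(t,\cdot)$, regard $T:=W_\psi^2/8$ as a function of $t\leq0$ and $z:=\sqrt W\in(0,\infty)$. These are Crocco's variables. A direct computation gives
\[
T_z=\tfrac12\sqrt W\,W_{\psi\psi}\in[c_0,C],\qquad zT_t=2TT_{zz}+T_z(1-T_z).
\]
By \eqref{limit}, $T\to0$ as $z\to0$. So $c_0\leq T/z\leq C$.

Let $k:=\inf T/z$, and take a minimizing sequence $(t_j,z_j)$. The functions $z_j^{-1}T(t_j+z_j^2t,z_jz)$ solve the same equation with the same bounds. By interior estimates, a subsequence converges to a solution $\hat T\geq kz$ with equality at $(0,1)$. At that point $\hat T_t\leq0$, $\hat T_z=k$ and $\hat T_{zz}\geq0$. So $k(1-k)\leq0$, that is, $k\geq1$. In the same way $\sup T/z\leq1$.

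Thus $T\equiv z$. This means $W_\psi^2=8\sqrt W$, and $W_t=2(T_z-1)=0$ where $W>0$. Since $W(0,0)=0$, we get $W=(9/2)^{2/3}|\psi|^{4/3}$.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{thm:class}:}\
By Lemma \ref{lem:grad}, $u$ and $u_y=w_\psi/2$ tend to $0$ at each stagnation point. Propositions \ref{prop:inv} and \ref{prop:vis} give the dichotomy. In both cases the point is isolated in $\cS$. Since $\cS$ is a closed subset of $I$, it is finite. If $b>0$ and $\cS=\emptyset$, then $w$ has a positive lower bound on $[0,x^*)\times[0,\infty)$ by Lemma \ref{lem:apriori}. The solution would then continue past $x^*$.
{\hfill$\Box$}

\section{Selection of the singularity}

\subsection{Viscous points are exceptional}\ \medskip

\noindent
{\bf Proof of Theorem \ref{thm:generic}:}\
Let $w$ have a viscous point $\psi^*$, and let $B$ be the box of subsection \ref{sub:vis}. Fix $\alpha>0$ with $s\geq2\alpha p'$ in $B$.

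(ii) By Lemma \ref{lem:comp} (i), $-w_x\geq0$. Also $\cL(-w_x)=2p''\geq0$, and $w_x(0,\cdot)\not\equiv0$ because $u_0$ is bounded. By the strong maximum principle, $-w_x$ has a positive lower bound on the parabolic boundary of $B$. Lemma \ref{lem:comp} (ii) gives $-w_x\geq\ep w^{-\alpha}$ in $B$, contrary to Lemma \ref{lem:grad}.

(i) Let $w$ correspond to $\sigma_0$, and let $\tilde w$ correspond to some $\sigma\leq\sigma_0-\ep$, with $\ep>0$ small. By Lemma \ref{lem:comp} (i), $D:=w-\tilde w\geq0$. Hence $x^*(\sigma)\leq x^*(\sigma_0)$. We claim that
\begin{equation}\label{holder}
x^*(\sigma)\leq x^*(\sigma_0)-c\,\ep^{1/(1+\alpha)},
\end{equation}
with $c>0$ independent of $\sigma$ and $\ep$. We may assume that $\tilde w$ exists beyond the initial time of $B$. In what follows $x<x^*(\sigma)$.

We have $\tilde\cL D=0$ and $D(0,\cdot)\geq\ep\phi$. Consider the union of two thin strips around the sides of $B$ and of a large rectangle in $\{\psi>0\}$ running from $x=0$ to the initial time of $B$. On this fixed set $w\geq2\eta$ for some $\eta>0$. At its points where $D<\eta$, the operator $\tilde\cL$ is uniformly parabolic with bounded coefficients, uniformly in $\sigma$.

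Now use the barriers from the proof of the strong maximum principle, multiplied by $\ep$. They depend only on these bounds, and they can touch $D$ only where $D<\eta$. They give $D\geq c\ep$ on the parabolic boundary of $B$. By Lemma \ref{lem:comp} (ii),
\[
w\geq D\geq c\,\ep\,w^{-\alpha}\quad\mbox{in }B\cap\{x<x^*(\sigma)\}.
\]
Since $w(x,\psi^*)\leq C(x^*(\sigma_0)-x)$, letting $x\to x^*(\sigma)$ proves \eqref{holder}.

The function $\hat x(\sigma):=\sup_{\sigma'\leq\sigma}x^*(\sigma')$ is nondecreasing, and $\hat x(\sigma_0)=x^*(\sigma_0)<\infty$. By \eqref{holder} its left derivative at $\sigma_0$ is infinite. By Lebesgue's theorem on monotone functions, such points $\sigma_0$ form a null set.
{\hfill$\Box$}

\subsection{Counting the valleys}\ \medskip

\noindent
{\bf Proof of Theorem \ref{thm:MRS}:}\
(i) Let $Y$ be as in \eqref{head}, let $2k$ be the sum of the orders, and fix $x$ close to $x^*$. Near an inviscid point of order $n$, $Y$ is asymptotic to $aH_n$. So $Y(x,\cdot)$ is negative at $n/2$ points there, separated by points where it is positive. At a viscous point $Y(x,\psi^*)<0$ by \eqref{vis}. Between two stagnation points $Y(x,\cdot)$ takes positive values. Altogether we have $k$ negative points separated by positive ones. If $b=0$ there is one more, since $Y(x,0)<0<Y(x,\psi_0)$.

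For large $\psi''$ we have $Y>0$ on $[0,x]\times\{\psi''\}$, because $Y\to U(x^*)^2$ at infinity. By Lemma \ref{lem:zero} (ii), the set $\{Y<0\}$ has at least $k$ components on the parabolic boundary of $[0,x]\times[0,\psi'']$, and at least $k+1$ if $b=0$.

On the wall $Y=b^2-\varpi$ increases with $x$. So the negative part of the wall is empty or attached to the corner $(0,0)$. The number of components is therefore that of a sublevel set of $w_0$, which is at most $N$.

(ii) By (i) and Theorem \ref{thm:class} there is exactly one stagnation point, and its order is $2$. If it is inviscid, then $w=(1+o(1))(\varpi+a(\psi-\psi^*)^2)$ near $(x^*,\psi^*)$, and $w$ has a positive lower bound elsewhere. The stated limits follow from $y(x,\psi)=\int_0^\psi w^{-1/2}d\psi$ and
\[
\int_0^\zeta\frac{d\zeta'}{\sqrt{\varpi+a\zeta'^2}}=\frac1{\sqrt a}\operatorname{arsinh}\Big(\zeta\sqrt{a/\varpi}\Big).
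\]
{\hfill$\Box$}

\begin{remark}\label{rem:sep}\rm
Thick slow layers do separate. Suppose $w_0\leq\delta$ on $[R,3R]$. Comparison on this interval gives
\[
w\leq\delta+2M^2R^{-2}(\psi-2R)^2+4M^3R^{-2}x-\big(U(0)^2-U(x)^2\big).
\]
So $x^*\leq x_1<X$ as soon as $\delta+4M^3R^{-2}x_1\leq U(0)^2-U(x_1)^2$. If $b^2<U(0)^2-U(x_1)^2$, this covers increasing inflows which rise slowly enough, including some with $u_0''\leq p'(0)$.
\end{remark}

\subsection{The transition case}\ \medskip

\noindent
{\bf Proof of Theorem \ref{thm:trans}:}\
{\it Step 1. Two traveling lower solutions.} Fix $x_0<X$, and put $g_\infty:=\frac12\min\{b^2,U(0)^2\}$. Choose $k$ with $\frac49(k/e)^{3/2}>2\max_{[0,x_0]}p'+1$. Let $g$ be a nondecreasing function, smooth on $(0,\infty)$, with
\[
g(\zeta)=0\ \ (\zeta\leq0),\qquad g(\zeta)=k\zeta^{4/3}\ \ (\zeta>0\mbox{ small}),\qquad g(\zeta)=g_\infty\ \ (\zeta\geq1).
\]
For $\ep\in\R$ set $\underline w:=e^{-Kx}g(\pm(\psi-3)-\ep+x)$. Where $\underline w>0$,
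\[
\underline w_x-\sqrt{\underline w}\,\underline w_{\psi\psi}+2p'=e^{-Kx}(g'-Kg)-e^{-3Kx/2}\sqrt g\,g''+2p' .
\]
Let $x\leq\min\{x_0,1/K\}$. The right side is negative for small $\zeta$ by the choice of $k$, and for all other $\zeta$ if $K$ is large.

Fix such a $K$, and a positive $x_1\leq\min\{1,x_0,1/K\}$ with $U(x_1)^2>g_\infty$. By comparison, $w_0>g(|\psi-3|-\ep)$ implies $w\geq e^{-1}g(x-\ep)$ for $x\leq x_1$, $x<x^*$. With $\ep=x_1/2$ this gives
\begin{equation}\label{gap}
w_0>g(|\psi-3|-x_1/2)\quad\Longrightarrow\quad x^*\notin(x_1/2,x_1].
\end{equation}
With $\ep=-1$ it shows that $x^*>x_1$ if $w_0>g_\infty$.

{\it Step 2. The family.} Take an admissible $w_0$ as in \eqref{gap} which equals $\delta$ for $|\psi-3|\leq x_1/4$. We can keep $w_0\leq M^2$ with $M$ independent of $\delta$. Put $\zeta=\psi-3$ and $\kappa=\min_{[0,x_1]}p'$. For a large $A$ independent of $\delta$, comparison on this interval gives
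\[
w\leq\delta-\kappa x+A(\zeta^4+12M\zeta^2x+12M^2x^2).
\]
Hence $x^*\leq2\delta/\kappa\leq x_1/2$ when $\delta$ is small.

Let $\phi\in C_c^\infty((0,\infty))$ be nonnegative, and positive on $[1,5]$. For the data $w_0+\sigma\phi$, the function $x^*(\sigma)$ is nondecreasing, and it exceeds $x_1$ for large $\sigma$. The set $\{\sigma\geq0\mid x^*(\sigma)>x_1\}$ is open by continuous dependence, so it equals $(\sigma^*,\infty)$. By \eqref{gap}, $x^*(\sigma)\leq x_1/2$ for $\sigma\leq\sigma^*$.

{\it Step 3. The threshold.} Let $L$ be given by Lemma \ref{lem:wide} with $\bar x=x_1$, for all $\sigma$ near $\sigma^*$. Suppose that the solution with $\sigma=\sigma^*$ has an inviscid point $\psi^*$. Take $x'$ close to $x^*=x^*(\sigma^*)$, and put $\delta':=3p'(x^*)(x^*-x')$. Then $x'+\delta'/\kappa<x_1$, and by \eqref{inv},
\[
w(x',\psi)<\delta'\quad\mbox{for }|\psi-\psi^*|\leq L\delta'^{3/4}.
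\]
This inequality persists for $\sigma$ slightly larger than $\sigma^*$. Lemma \ref{lem:wide} then gives $x^*(\sigma)<x_1$, a contradiction. By Theorem \ref{thm:class}, the threshold solution has stagnation points, and all of them are viscous.
{\hfill$\Box$}

\end{document}
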